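\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[left=1.5in,top=1in,right=1.5in,bottom=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Griff}{\mathrm{Griff}}
\newcommand{\Km}{\mathrm{Km}}
\newcommand{\wS}{\widetilde S}

\begin{document}

\title[Minimal classes over number fields]{Minimal classes and Ceresa cycles of cubic threefolds over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

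\begin{abstract}
Engel, de Gaay Fortman and Schreieder proved that the minimal class on the intermediate Jacobian $J$ of a very general cubic threefold is not algebraic. Their theorem does not apply to any cubic defined over a number field. We give an obstruction that does. For a density one set of cubic threefolds over $\Q$, we show that if a one-cycle $Z$ on $J_\C$ represents an odd multiple of the minimal class, then $Z-[-1]_*Z$ has infinite order modulo algebraic equivalence. For these cubics the cycle $\Theta^4/4!$ is therefore not integral in the Chow group of $J_\C$, and the integral Hodge conjecture fails for the Kummer variety of $J$. We do not decide whether these cubics are stably irrational.
\end{abstract}

\maketitle

\section{Introduction and recollection about minimal classes}\label{sIntro}

A principally polarized abelian variety $(A,\Theta)$ of dimension $g$ carries the integral Hodge class
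\[
\gamma=\frac{[\Theta]^{g-1}}{(g-1)!}\in H^{2g-2}(A,\Z),
\]
called the minimal class. If $A$ is the intermediate Jacobian $J_X$ of a smooth cubic threefold $X$, then $X$ can be stably rational only if $\gamma$ is algebraic \cite{Voi17}. This was the motivation for the degenerations of $J_X$ constructed by B\"ohning, von Bothmer and Buhr \cite{BBB21}. Engel, de Gaay Fortman and Schreieder have since shown that $\gamma$ is not algebraic for very general $X$ \cite{EGFS25}; see \cite{ES26}, \cite{Voi26} for further developments. In the other direction, Tschinkel and Zhang found stably rational smooth cubic threefolds over $\Q$ \cite{TZ26}.

The proof in \cite{EGFS25} uses a degeneration with many independent parameters, so it gives no information about a cubic with algebraic coefficients. Here we replace those parameters by the Galois conjugates of a single prime of bad reduction.

We call a one-cycle $Z$ on $A_\C$ \emph{odd} if $[Z]=m\gamma$ with $m$ odd. We write $Z^-=[-1]_*Z$, and call $Z-Z^-$ the \emph{Ceresa cycle} of $Z$. It defines an element of the group $\Griff_1(A_\C)$ of homologically trivial one-cycles modulo algebraic equivalence.

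\medskip

Our results are as follows.

\begin{enumerate}
\item
Let $A$ be defined over a number field, with $g\ge3$. We call $A$ \emph{admissible} if its $2$-adic Galois image is large and it has a suitable prime of toric rank one (Definition \ref{dAdmissible}). For admissible $A$, the Ceresa cycle of every odd cycle has infinite order in $\Griff_1(A_\C)$ (Theorem \ref{tMain}). There is no condition on the field of definition of the cycle. It follows that the rational cycle $\Theta^{g-1}/(g-1)!$ is not integral, even modulo torsion and algebraic equivalence, and that the integral Hodge conjecture fails for the Kummer variety of $A$ (Corollary \ref{cMain}).
\item
The intermediate Jacobian is admissible for a set of cubic forms over $\Z$ of density one, so all of this applies to almost every cubic threefold over $\Q$ (Theorem \ref{tCubics}). Such a cubic can be stably rational over $\C$ only if $J_X$ carries a homologically trivial one-cycle whose primitive Abel--Jacobi invariant has infinite order.
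\end{enumerate}

This falls short of exhibiting a stably irrational cubic threefold over a number field. We settle the integrality of the minimal \emph{cycle}, but the algebraicity of its \emph{cohomology class} stays open; see Remark \ref{rGap}. The integrality of the cycle is the question that arises in the study of divided powers and integral Fourier transforms on Chow groups \cite{MP10}, \cite{BGF23}.

Our invariant is a $2$-adic version of the harmonic volume of Harris \cite{Har83}. The relation between the Ceresa cycle of a curve and the Galois action on its fundamental group is due to Hain and Matsumoto \cite{HM05}, and its behaviour under degeneration was studied in \cite{CEL20}. We prove the form of this relation that we need. The idea of combining a constraint at one prime with a large Galois group goes back to Bloch and Esnault \cite{BE96}; see also \cite{Tot16}. What we add is that the constraints at all the conjugates of a prime of toric rank one determine the parity of $m$.

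\medskip

We end this section by stating three known results that are used in Section \ref{sCubics}.

\begin{theorem}[\cite{Voi17}]\label{tVoisin}
A smooth complex cubic threefold $X$ has a Chow decomposition of the diagonal if and only if the minimal class of $J_X$ is algebraic. In particular, this class is algebraic if $X$ is stably rational.
\end{theorem}

\begin{theorem}[\cite{Beau86}]\label{tBeauville}
For a smooth complex cubic threefold $X$ there is a quadratic form $q$ on $H^3(X,\Z/2)$, refining the intersection pairing, such that the monodromy group of the family of all smooth cubic threefolds is the stabilizer of $q$ in $\Sp(H^3(X,\Z))$.
\end{theorem}

\begin{theorem}[{\cite[\S10.6 and Chapter 13]{Ser97}}]\label{tSerre}
Let $\mathcal U$ be a dense open subset of $\mathbb A^n_\Q$, and let $\pi_1(\mathcal U)\to\mathrm{GL}_r(\Z_2)$ be a continuous representation. For all $u\in\mathcal U(\Q)$ outside a thin set, the Galois group of $u$ has the same image as $\pi_1(\mathcal U)$. The integral points of a thin set have density zero in $\Z^n$.
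\end{theorem}

\section{Odd cycles and their Abel--Jacobi invariants}\label{sOddCycles}

In this section $(A,\Theta)$ is a principally polarized abelian variety of dimension $g\geq3$ over a number field $k$. We fix $\bar k\subset\C$, write $G_L$ for the absolute Galois group of a finite extension $L$ of $k$, and denote base change to $\bar k$ by a bar.

Let $T$ be the $2$-adic Tate module of $A$ and put
\[
H=\mathrm{Hom}(T,\Z_2)=H^1(\bar A,\Z_2),\qquad \langle x,y\rangle=\int_\gamma x\cup y\in\Z_2(-1).
\]
This pairing is alternating and unimodular. We identify $\Z_2(-1)$ with $\Z_2$ whenever the Galois action plays no role. A \emph{quadratic form} on $H$ will mean a map $q\colon H/2H\to\F_2$ with $q(x+y)=q(x)+q(y)+\langle x,y\rangle$. We write $\Gamma_q$ for its stabilizer in $\Sp(H)$.

\begin{definition}\label{dAdmissible}
We call $A$ \emph{admissible} if there are a quadratic form $q$ (of Arf invariant $1$ in case $g=3$), a vector $a\in H$ with $q(a)=1$, and a place $v$ of $\bar k$ of odd residue characteristic, with the following properties.
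\begin{enumerate}
\item[(a)] The image of $G_k$ in $\mathrm{GL}(H)$ contains $\Gamma_q$.
\item[(b)] The inertia group of $v$ acts on $H$ through a nontrivial group of transformations $x\mapsto x+c\langle x,a\rangle a$ with $c\in\Z_2$.
\item[(c)] A geometric Frobenius element $\phi\in G_k$ at $v$ has an eigenvalue $\alpha$ on $a^\perp/\Z_2a$ such that $\alpha^2/N$ is not a root of unity. Here $N$ is the order of the residue field of $k$ at $v$.
\end{enumerate}
\end{definition}

We assume from now on that $A$ is admissible. We put
\[
U=a^\perp,\qquad V=U/\Z_2a .
\]
By \cite[Exp.~IX]{SGA7}, condition (b) means that $A$ has semistable reduction of toric rank one at $v$. Inertia acts trivially on $U$, we have $\phi a=\pm a$, and $V$ is the first cohomology of the abelian part of the reduction. So the eigenvalues of $\phi$ on $V$ have absolute value $N^{1/2}$. Condition (c) says that the abelian part is not supersingular.

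\medskip

We next recall the $2$-adic Abel--Jacobi map \cite[\S9]{Jan90}, in its dual form. Let $Y$ be a disjoint union of smooth projective curves $Y_j$ mapping to $A$, all defined over $L$. Suppose that the image $W$ of $\sum n_j[Y_j]$ is homologically trivial. With $\Q_2$-coefficients there is an exact sequence
\[
H^2(\bar A)\to H^2(\bar Y)\to H^3(\bar A,\bar Y)\to H^3(\bar A)\to0,
\]
where $H^*(\bar A,\bar Y)$ is the relative cohomology of the map $\bar Y\to\bar A$. The linear form $\int_W=\sum n_j\int_{Y_j}$ on $H^2(\bar Y)$ kills $H^2(\bar A)$. Pushing out along it gives an extension of $H^3(\bar A)$ by $\Q_2(-1)$. Up to sign, its class is the Abel--Jacobi invariant of $W$. This invariant is additive, depends only on the rational equivalence class of $W$, and is compatible with correspondences.

Let $P\subset H^3(\bar A,\Q_2)=\Lambda^3H\otimes\Q_2$ be the primitive part, that is, the kernel of contraction with the pairing.

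\begin{definition}\label{dNu}
The \emph{primitive Abel--Jacobi invariant} of $W$ is the restriction of this extension to $P$,
\[
\nu(W)\in\varinjlim_L\mathrm{Ext}^1_{G_L}\bigl(P,\Q_2(-1)\bigr).
\]
\end{definition}

The target is a $\Q_2$-vector space. We have $\nu(W^-)=-\nu(W)$ because $[-1]$ acts on $P$ by $-1$.

\begin{lemma}\label{lAlgebraic}
The invariant $\nu$ vanishes on algebraically trivial cycles. Hence it defines a homomorphism on $\Griff_1(\bar A)=\Griff_1(A_\C)$.
\end{lemma}

\begin{proof}
It suffices to treat $W=\Xi_*d$, where $d$ is a divisor of degree zero on a smooth projective curve $D$ and $\Xi$ is a two-cycle on $D\times A$, all defined over some $L$. The extension attached to $W$ is pulled back along $\Xi^*\colon H^3(\bar A)\to H^1(\bar D)(-1)$. In Betti cohomology $\Xi^*$ kills $H^{3,0}(A)$, which is nonzero and primitive. So the kernel of $\Xi^*$ on $P$ is nonzero. This kernel is stable under $G_L$. By (a), the image of $G_L$ contains an open subgroup of $\Sp(H)$, and such a subgroup acts irreducibly on $P$. Hence $\Xi^*$ vanishes on $P$.
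\end{proof}

Now let $Z$ be a one-cycle on $A_\C$ with $[Z]=m\gamma$. Up to algebraic equivalence we may assume that $Z$ is defined over $\bar k$, and we may translate its components separately. So we write
\[
Z=\sum_in_i\,f_{i*}[C_i],
\]
where the $C_i$ are smooth projective connected curves with base points $o_i$, and the $f_i\colon C_i\to A$ are nonconstant maps with $f_i(o_i)=0$. Choose $L$ over which all these data are defined.

The alternating form $\int_{C_i}f_i^*(x\cup y)$ on $H$ is invariant under an open subgroup of $\Sp(H)$. Therefore it equals $m_i\langle x,y\rangle$ for some $m_i\in\Z_2$, and $\sum n_im_i=m$.

Let $\Pi_i$ be the maximal pro-$2$ quotient of $\pi_1(\bar C_i,o_i)$. The group $G_L$ acts on $\Pi_i$, and $f_i$ induces an equivariant homomorphism $\Pi_i\to T$. Each $C_i$ has positive genus. So the continuous cochain complexes of $\Pi_i$ and $T$ compute the $2$-adic cohomology of $\bar C_i$ and $\bar A$, compatibly with $f_i$ and with $G_L$. Our convention for a $1$-cochain $F$ is
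\[
(dF)(g,h)=F(g)+F(h)-F(gh).
\]
We regard $\kappa\in H\otimes H$ as a bilinear function on $T\times T$, hence as a $2$-cocycle.

\begin{definition}\label{dModules}
We introduce four $G_L$-modules.
\begin{enumerate}
\item $K\subset H\otimes H$ is the kernel of $x\otimes y\mapsto\langle x,y\rangle$.
\item $S\subset K\otimes H$ is the common kernel of the three contractions $H^{\otimes3}\to H(-1)$.
\item $M$ consists of the tuples $(\kappa,(F_i))$, where $\kappa\in K$ and the $F_i\colon\Pi_i\to\Z_2$ are continuous functions with $dF_i=f_i^*\kappa$.
\item $\wS$ is the preimage of $S$ under $M\otimes H\to K\otimes H$.
\end{enumerate}
\end{definition}

For $\kappa\in K$ the class of $f_i^*\kappa$ in $H^2(\bar C_i,\Z_2)$ is zero, so $M\to K$ is surjective. Its kernel is $\bigoplus_iH^1(\bar C_i,\Z_2)$. We obtain an exact sequence
\begin{equation}\label{eSequence}
0\to\bigoplus_iH^1(\bar C_i,\Z_2)\otimes H\to\wS\to S\to0 .
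\end{equation}
On the left-hand term we have the equivariant linear form
\[
c\bigl((u_i)\otimes z\bigr)=\sum_in_i\int_{C_i}u_i\cup f_i^*z\in\Z_2(-1).
\]

\begin{lemma}\label{lSplitting}
Suppose that $\nu(Z-Z^-)=0$. Then, after enlarging $L$, the form $c$ extends to a $G_L$-equivariant linear map $\lambda\colon\wS\to\Q_2(-1)$.
\end{lemma}

\begin{proof}
Let $Y$ consist of two copies of each $C_i$, mapped to $A$ by $f_i$ and by $-f_i$. A class in $H^3(\bar A,\bar Y)$ is represented by a tuple $(\xi;\eta_i,\eta_i')$, where $\xi$ is a $3$-cocycle on $T$ and $\eta_i,\eta_i'$ are $2$-cochains on $\Pi_i$ with $d\eta_i=f_i^*\xi$ and $d\eta_i'=(-f_i)^*\xi$. Define $\Psi\colon M\otimes H\to H^3(\bar A,\bar Y)$ by
\[
(\kappa,(F_i))\otimes z\longmapsto\bigl(\kappa\cup z;\ F_i\cup f_i^*z,\ -F_i\cup f_i^*z\bigr).
\]
This tuple is a relative cocycle. Indeed $d(F_i\cup f_i^*z)=f_i^*(\kappa\cup z)$, and the function $\kappa\cup z$ is trilinear, so it changes sign under $[-1]$. The map $\Psi$ is equivariant.

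Let $E\subset H^3(\bar A,\bar Y)$ be the preimage of $P$. The image of $S$ in $\Lambda^3H$ is primitive, so $\Psi(\wS)\subset E$. The hypothesis says that for $L$ large there is an equivariant map $\rho\colon E\to\Q_2(-1)$ with
\[
\rho(0;\eta_i,\eta_i')=\sum_in_i\int_{C_i}(\eta_i-\eta_i').
\]
Thus $\rho\circ\Psi$ restricts to $2c$, and we take $\lambda=\frac12\,\rho\circ\Psi$.
\end{proof}

For the next two lemmas we assume that $\lambda$ exists. Since $c$ takes integral values, \eqref{eSequence} shows that $\lambda$ induces a linear map
\[
\ell\colon S\to\Q_2/\Z_2 .
\]
Enlarging $L$ further changes neither $\lambda$ nor $\ell$. We compute $\ell$ on two kinds of tensors.

\begin{lemma}\label{lSymmetric}
If $s=\sum_jx_j\otimes x_j\otimes z_j$ lies in $S$, then
\[
\ell(s)=\frac m2\sum_j\langle x_j,z_j\rangle .
\]
\end{lemma}

\begin{proof}
For a symmetric tensor $\kappa\in H\otimes H$, the function $t\mapsto-\frac12\kappa(t,t)$ on $T$ has coboundary $\kappa$. Pulling it back to the $\Pi_i$ gives an element $e(\kappa)\in M\otimes\Q_2$ above $\kappa$, and $e$ is linear and equivariant. Hence $\lambda\circ(e\otimes\mathrm{id})$ is an equivariant map from a submodule of $H^{\otimes3}$ to $\Q_2(-1)$. At a prime of good reduction its source has weight $3$ and its target has weight $2$, so it is zero.

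For $x\in H$, the function $\frac12(x-x^2)$ on $T$ has values in $\Z_2$ and coboundary $x\otimes x$. So
\[
e(x\otimes x)+\tfrac12\bigl(0,(f_i^*x)\bigr)
\]
lies in $M$. Therefore $(e\otimes\mathrm{id})(s)+\frac12\sum_j(f_i^*x_j)\otimes z_j$ is a lift of $s$ to $\wS$. The value of $\lambda$ on this lift is $\frac12\sum_j\sum_in_im_i\langle x_j,z_j\rangle$.
\end{proof}

Let $\mu$ be the group of all roots of unity. Let $R_v\subset U\otimes U$ be the intersection of $U\otimes U$ with the sum of the generalized eigenspaces of $\phi$ for the eigenvalues outside $N\mu$. Since $\phi$ acts on $\Z_2(-1)$ by $N$, we have $R_v\subset K$. Since $U=a^\perp$, it follows that $R_v\otimes a\subset S$.

\begin{lemma}\label{lLocal}
The map $\ell$ vanishes on $\sigma(R_v\otimes a)$ for every $\sigma\in G_k$.
\end{lemma}

Here $\sigma$ is not required to fix $Z$ or $\ell$. This is why the field of definition of $Z$ does not matter.

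\begin{proof}
The place $\sigma v$ satisfies condition (b) with $\sigma a$ in place of $a$, and $R_{\sigma v}=\sigma R_v$. The argument below uses only (b), so we may assume that $\sigma=1$.

Enlarge $L$ so that every $C_i$ has a semistable model at $v$. Let $G_v\subset G_L$ be the decomposition group and $C_i^0$ the geometric special fibre. Let $\Pi_i^0$ be the maximal pro-$2$ quotient of the fundamental group of $C_i^0$, based at the reduction of $o_i$. There is a $G_v$-equivariant specialization map $\Pi_i\to\Pi_i^0$. It identifies $H^1(C_i^0,\Z_2)$ with the inertia invariants in $H^1(\bar C_i,\Z_2)$, see \cite[Exp.~IX, \S12]{SGA7}. In particular $f_i^*U\subset H^1(C_i^0,\Z_2)$. So for $\kappa\in U\otimes U$ the cocycle $f_i^*\kappa$ comes from a bilinear cocycle $\kappa_i$ on $\Pi_i^0$.

Let $\phi'\in G_v$ be a geometric Frobenius element, and let $N^r$ be the order of the residue field of $L$ at $v$. Then $\phi'$ acts on $U$ as $\phi^r$. So it has no eigenvalue in $N^r\mu$ on $R_v$.

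The natural map
\[
H^2(\Pi_i^0,\Z_2)\to H^2(C_i^0,\Z_2)
\]
is injective. This follows from the Hochschild--Serre sequence, because the maximal pro-$2$ cover of $C_i^0$ has no first cohomology with coefficients in $\Z/2^n$. The target is a sum of copies of $\Z_2(-1)$, one for each component of $C_i^0$. It is torsion-free, and all eigenvalues of $\phi'$ on it lie in $N^r\mu$. Hence the equivariant map $R_v\to H^2(\Pi_i^0,\Z_2)$ sending $\kappa$ to the class of $\kappa_i$ is zero. So for $\kappa\in R_v$ there are continuous functions $F_i^0\colon\Pi_i^0\to\Z_2$ with $dF_i^0=\kappa_i$.

Let $M_v\subset M$ consist of the tuples $(\kappa,(F_i))$ with $\kappa\in R_v$ and with each $F_i$ pulled back from such an $F_i^0$. We have shown that there is an exact sequence of $G_v$-modules
\[
0\to\bigoplus_iH^1(C_i^0,\Z_2)\to M_v\to R_v\to0 .
\]
The eigenvalues of $\phi'$ on the left-hand term have absolute value $1$ or $N^{r/2}$, and $\phi'a=\pm a$. Thus $N^r$ is not an eigenvalue of $\phi'$ on $M_v\otimes a\subset\wS$. As $\lambda$ is equivariant, it vanishes on $M_v\otimes a$. This module surjects onto $R_v\otimes a$, so $\ell(R_v\otimes a)=0$.
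\end{proof}

It remains to see that $R_v$ is large enough. Let $\omega\in\Lambda^2V$ be the bivector dual to the symplectic form on $V$.

\begin{lemma}\label{lLarge}
The module $R_v$ contains $a\otimes U$, and its image in $\Lambda^2(V/2V)$ is not contained in $\F_2\,\omega$.
\end{lemma}

\begin{proof}
The eigenvalues of $\phi$ on $a\otimes U+U\otimes a$ have absolute value at most $N^{1/2}$. So $R_v$ contains this module, and is the preimage of the analogously defined submodule of $V\otimes V$.

Let $\mathcal O$ be the ring of integers in a finite extension of $\Q_2$ containing the eigenvalues of $\phi$, and let $\F$ be its residue field. Let $\alpha$ be as in (c). Let $V'\subset V\otimes\mathcal O$ be the saturated submodule spanned by the generalized eigenvectors whose eigenvalue $\beta$ satisfies $\alpha\beta\notin N\mu$.

The eigenvalues $\beta$ and $N/\beta$ have the same multiplicity. They cannot both fail this condition, since then $\alpha^2\in N\mu$. So $V'$ has rank at least $g-1\geq2$. It contains a primitive eigenvector $x$ for $\alpha$. Choose $y\in V'$ such that $x$ and $y$ are independent over $\F$. Then $x\otimes y$ lies in the image of $R_v\otimes\mathcal O$. The bivector $x\wedge y$ has rank $2$ over $\F$, whereas $\omega$ has rank $2g-2\geq4$. So the image of $R_v$ does not lie in $\F_2\,\omega$.
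\end{proof}

\begin{theorem}\label{tMain}
Let $A$ be admissible and let $Z$ be an odd one-cycle on $A_\C$. Then $\nu(Z-Z^-)\neq0$. In particular, $Z-Z^-$ has infinite order in $\Griff_1(A_\C)$.
\end{theorem}

\begin{proof}
Write $[Z]=m\gamma$ and suppose that $\nu(Z-Z^-)=0$. Lemma \ref{lSplitting} gives a map $\ell\colon S\to\Q_2/\Z_2$. By (a), every element of $\Gamma_q$ is the image of some $\sigma\in G_k$. So Lemmas \ref{lSymmetric}, \ref{lLocal} and \ref{lLarge} show that $\ell$ and $R=R_v$ satisfy the hypotheses of Lemma \ref{lAppendix}. Hence $m$ is even.
\end{proof}

Let $b\colon\widetilde A\to A$ be the blowup of the $2$-torsion points, and let $\pi\colon\widetilde A\to\Km(A)$ be the quotient by $[-1]$. The Kummer variety $\Km(A)$ is smooth, projective and defined over $k$.

\begin{corollary}\label{cMain}
Let $A$ be admissible.
\begin{enumerate}
\item[(A)] No odd multiple of $\Theta^{g-1}/(g-1)!$ lies in the image of
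\[
\mathrm{CH}_1(A_\C)\to\bigl(\mathrm{CH}_1(A_\C)/\mathrm{alg}\bigr)\otimes\Q .
\]
\item[(B)] There is an integral Hodge class of degree $2g-2$ on $\Km(A)_\C$ no odd multiple of which is algebraic.
\end{enumerate}
\end{corollary}

\begin{proof}
\fbox{Part (A):} The divisors $\Theta$ and $\Theta^-$ are algebraically equivalent. So a cycle mapping to an odd multiple of $\Theta^{g-1}/(g-1)!$ would be odd and would have torsion Ceresa cycle. This contradicts Theorem \ref{tMain}.

\medskip

\fbox{Part (B):} A symplectic basis of $H_1(A_\C,\Z)$ expresses $\gamma$ as the sum of the classes of $g$ oriented real subtori $\Sigma_j$ of dimension two. Each $\Sigma_j$ is stable under $[-1]$ and contains four $2$-torsion points. Near each of these points the inclusion is given by an injective real linear map $\C\to\C^g$, and the space of such maps is connected.

Choose a path $h_t$ of such maps that is complex linear for $t$ near $0$ and equal to the given map for $t\geq\varepsilon$. Replace the inclusion near the point by $u\mapsto h_{|u|}(u)$. This does not change its homotopy class, and the new map still commutes with $[-1]$. It lifts to an equivariant map $\Sigma_j\to\widetilde A$, whose class we call $\tilde\gamma_j$. The lift descends to a map from the sphere $\Sigma_j/\pm1$ to $\Km(A)$, whose class we call $\beta_j$.

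We have $\pi_*\tilde\gamma_j=2\beta_j$. Since $\tilde\gamma_j$ is invariant under the involution, $\pi^*\pi_*\tilde\gamma_j=2\tilde\gamma_j$. As $H_2(\widetilde A,\Z)$ is torsion-free, we get $\pi^*\beta_j=\tilde\gamma_j$.

Put $\beta=\sum\beta_j$. Then $b_*\pi^*\beta=\gamma$. The kernel of $b_*$ is spanned by lines in the exceptional divisors, so $\pi^*\beta$ is a Hodge class, and hence so is $\beta$. If a cycle $W$ represented an odd multiple of $\beta$, then $Z=b_*\pi^*W$ would be an odd cycle with $Z^-=Z$. This again contradicts Theorem \ref{tMain}.
\end{proof}

\begin{remark}\label{rHyperelliptic}
The restriction on $q$ for $g=3$ cannot be dropped. The monodromy group of hyperelliptic curves of genus $3$ is the stabilizer of a form of Arf invariant $0$, and such a curve is a symmetric cycle of minimal class in its Jacobian.
\end{remark}

\section{The application to cubic threefolds}\label{sCubics}

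In this section $F\in\Z[x_0,\dots,x_4]$ is a cubic form defining a smooth threefold $X$ over $\Q$. The intermediate Jacobian $J_X$ is a principally polarized abelian fivefold over $\Q$, and there is an isomorphism of Galois modules
\[
H=H^1(\bar J_X,\Z_2)\simeq H^3(\bar X,\Z_2)(1)
\]
respecting the pairings up to sign \cite{CG72}, \cite{Del72}. Densities refer to the set $\Z^{35}$ of all cubic forms, ordered by the largest absolute value of a coefficient. The forms defining singular cubics have density zero.

\begin{definition}\label{dNodal}
Let $p>64$ be a prime. We say that $p$ is a \emph{nodal prime} for $F$ if there are coordinates over $\Z_p$ in which
\[
F\equiv x_0\,Q(x_1,\dots,x_4)+C(x_1,\dots,x_4)\pmod p
\]
and the following hold.
\begin{enumerate}
\item The quadric $\{Q=0\}$ and the curve $D=\{Q=C=0\}$ in $\P^3_{\F_p}$ are smooth.
\item We have $\#D(\F_p)\neq p+1$.
\item The coefficient of $x_0^3$ in $F$ is not divisible by $p^2$.
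\end{enumerate}
\end{definition}

This condition depends only on $F$ modulo $p^2$. By (1), the reduction $X_0$ of $X$ has exactly one singular point, and it is an ordinary node. By (3), the model $\{F=0\}$ over $\Z_p$ is regular.

\begin{lemma}\label{lNodal}
Let $v$ lie above a nodal prime $p$ for $F$. Then there is a primitive vector $a\in H$ such that the image of the inertia group of $v$ is the group of all maps $x\mapsto x+c\langle x,a\rangle a$ with $c\in\Z_2$. Moreover, condition (c) of Definition \ref{dAdmissible} holds.
\end{lemma}

\begin{proof}
All cohomology groups in this proof are geometric and have coefficients in $\Z_2$. The vanishing cycle $a$ gives an exact sequence
\[
0\to H^3(X_0)\to H^3(\bar X)\xrightarrow{\langle\,\cdot\,,a\rangle}\Z_2\to H^4(X_0)\to H^4(\bar X).
\]
Since the model is regular, the Picard--Lefschetz formula \cite[Exp.~XV]{SGA7} shows that inertia has the stated image.

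The blowup $\widetilde X_0$ of the node is the blowup of $\P^3$ along $D$, and the exceptional divisor over the node is the quadric $\{Q=0\}$. This quadric has no odd cohomology. So $H^3(X_0)$ surjects onto $H^3(\widetilde X_0)=H^1(D)(-1)$, and $H^4(X_0)$ is the kernel of the nonzero restriction map from $H^4(\widetilde X_0)\simeq\Z_2^2$ to the top cohomology of the quadric.

Thus $H^4(X_0)$ is free of rank one. It injects into $H^4(\bar X)$, because the square of the hyperplane class has nonzero image. Hence $\langle\,\cdot\,,a\rangle$ is surjective and $a$ is primitive.

We also see that $a^\perp$ surjects onto $H^1(D)$. The vector $a$ has weight zero and $D$ has genus $4$, so $a^\perp/\Z_2a\simeq H^1(D)$. If (c) failed, the trace $p+1-\#D(\F_p)$ would be $\sqrt p$ times an algebraic integer, and hence divisible by $p$. But it is nonzero and has absolute value at most $8\sqrt p<p$.
\end{proof}

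\begin{lemma}\label{lDensity}
The forms that have a nodal prime have density one.
\end{lemma}

\begin{proof}
Fix a large prime $p$ and a split smooth quadric $\{Q=0\}$ over $\F_p$. It has $(p+1)^2$ rational points. Choose the cubic form $C$ uniformly at random. Any four distinct points impose independent conditions on cubics. So the events that $C$ vanishes at a given rational point of the quadric have probability $1/p$, and any four of them are independent.

Put $\xi=\#D(\F_p)-(p+1)^2/p$. Then
\[
\mathbb E(\xi^2)=\frac{(p+1)^2(p-1)}{p^2}\geq p,\qquad
\mathbb E(\xi^4)\le3\,\mathbb E(\xi^2)^2+\mathbb E(\xi^2)\le4\,\mathbb E(\xi^2)^2 .
\]
By the Paley--Zygmund inequality, $\xi^2\geq p/2$ with probability at least $1/16$. In that case $\#D(\F_p)\neq p+1$. The forms $C$ for which $D$ is not a smooth curve lie on a hypersurface whose degree is bounded independently of $p$, so they have probability $O(1/p)$.

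There are at least $p^4$ positions for the node. For each of them there are $(\frac12+o(1))p^{10}$ split nondegenerate forms $Q$, and $p^{20}$ forms $C$. The node is unique, so no cubic form is counted twice. Condition (3) holds for a proportion $1-1/p$ of the lifts modulo $p^2$. So there are constants $\delta>0$ and $p_0$ such that every prime $p\geq p_0$ is nodal for a proportion at least $\delta/p$ of the forms modulo $p^2$.

By the Chinese remainder theorem, the forms without a nodal prime have upper density at most $\prod_{p_0\le p\le B}(1-\delta/p)$ for every $B$. This product tends to zero.
\end{proof}

\begin{theorem}\label{tCubics}
For a set of cubic forms $F\in\Z[x_0,\dots,x_4]$ of density one, the intermediate Jacobian $J_X$ is admissible. For these forms the following hold over $\C$.
\begin{enumerate}
\item The Ceresa cycle of every odd one-cycle on $J_X$ has infinite order modulo algebraic equivalence.
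\item No odd multiple of $\Theta^4/4!$ is integral in $\mathrm{CH}_1(J_X)\otimes\Q$, even modulo algebraic equivalence.
\item The integral Hodge conjecture for one-cycles fails on the fivefold $\Km(J_X)$, which is defined over $\Q$.
\item If $X$ is stably rational, then $\nu$ is nonzero on $\Griff_1(J_X)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal U\subset\mathbb A^{35}_\Q$ be the set of forms defining smooth cubics, and let $\Gamma$ be the image of $\pi_1(\mathcal U)$ in $\mathrm{GL}(H)$. The group $\Sp_{10}(\Z)$ is dense in $\Sp_{10}(\Z_2)$. So by Theorem \ref{tBeauville}, the image of the geometric fundamental group is $\Gamma_q$ for some quadratic form $q$.

This subgroup is normal in $\Gamma$. Two quadratic forms differ by a linear form, and $\Gamma_q$ fixes no nonzero linear form on $H/2H$. So $q$ is the only quadratic form fixed by $\Gamma_q$, and therefore $\Gamma$ preserves $q$.

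By Theorem \ref{tSerre} and Lemma \ref{lDensity}, for a set of forms of density one the Galois image is $\Gamma$ and there is a nodal prime. For such a form condition (a) of Definition \ref{dAdmissible} holds, and Lemma \ref{lNodal} gives (b) and (c).

It remains to check that $q(a)=1$. The transvection $x\mapsto x+\langle x,a\rangle a$ lies in $\Gamma$, so it preserves $q$. Since $a$ is primitive, there is an $x$ with $\langle x,a\rangle=1$. Then $q(x)=q(x+a)=q(x)+q(a)+1$, as required.

So $J_X$ is admissible. Assertions (1)--(3) follow from Theorem \ref{tMain} and Corollary \ref{cMain}. Assertion (4) follows from Theorems \ref{tVoisin} and \ref{tMain}.
\end{proof}

\begin{remark}\label{rGap}
By (4), any one of these cubics for which $\nu$ vanishes on $\Griff_1(J_X)$ would be a cubic threefold over $\Q$ that is not stably rational over $\C$. We cannot prove this vanishing for any of them, and we do not know whether to expect it. Admissibility alone cannot exclude odd cycles, since it does not prevent an abelian variety from being a Jacobian.
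\end{remark}

\appendix

\section{A lemma on symplectic lattices}\label{sAppendix}

Let $H$ be a free $\Z_2$-module of rank $2g\geq6$ with a unimodular alternating form. Let $q$ be a quadratic form on $H$, of Arf invariant $1$ if $g=3$, and let $a\in H$ satisfy $q(a)=1$. We keep the notation $\Gamma_q$, $K$, $S$, $U$, $V$ and $\omega$ of Section \ref{sOddCycles}.

\begin{lemma}\label{lAppendix}
Let $R\subset K\cap(U\otimes U)$ be a submodule that contains $a\otimes U$ and whose image in $\Lambda^2(V/2V)$ is not contained in $\F_2\,\omega$. Let $m\in\Z$, and let $\ell\colon S\to\Q_2/\Z_2$ be a linear map such that
\begin{enumerate}
\item[(i)] $\ell\bigl(\sum x_j\otimes x_j\otimes z_j\bigr)=\frac m2\sum\langle x_j,z_j\rangle$ whenever the argument lies in $S$;
\item[(ii)] $\ell$ vanishes on $h(R\otimes a)$ for all $h\in\Gamma_q$.
\end{enumerate}
Then $m$ is even.
\end{lemma}

We abbreviate $x\otimes y\otimes z$ to $[x,y,z]$. This tensor lies in $S$ if $x,y,z$ are pairwise orthogonal. The main step is the following.

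\begin{proposition}\label{pIsotropic}
Under these hypotheses, $\ell[x,y,z]=0$ whenever $x,y,z$ are pairwise orthogonal and $q(z)=1$.
\end{proposition}

\begin{proof}
The group $\Gamma_q$ acts transitively on the vectors with $q=1$. Modulo $2$ this is Witt's theorem. It then holds over $\Z_2$ because a symplectic basis of $H/2H$ can be lifted with the lift of its first vector prescribed. For $h\in\Gamma_q$ the map $\ell\circ h$ again satisfies (i) and (ii). So we may assume that $z=a$.

Let $\Lambda^2_0V$ be the kernel of the pairing on $\Lambda^2V$. The map $K\cap(U\otimes U)\to\Lambda_0^2V$ is surjective, and its kernel is spanned by the tensors $x\otimes x$ and $a\otimes x$ with $x\in U$. By (i) and (ii), the map $\kappa\mapsto\ell(\kappa\otimes a)$ kills these tensors. So it induces a linear map $\ell_a\colon\Lambda^2_0V\to\Q_2/\Z_2$.

Write $\tau_u(x)=x+\langle x,u\rangle u$. If $u\in U$ and $q(u)=1$, then $\tau_u$ lies in $\Gamma_q$ and fixes $a$. Every class in $V$ has such a representative, because $q(u+a)=q(u)+1$ for $u\in U$. The transvections $\tau_u$ with $u\in V$ generate a dense subgroup of $\Sp(V)$. So the stabilizer of $a$ in $\Gamma_q$, which is compact, surjects onto $\Sp(V)$.

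Choose $t=\sum x_j\wedge y_j$ in the image of $R$ whose reduction modulo $2$ is not in $\F_2\,\omega$. By (ii), the map $\ell_a$ vanishes on the $\Sp(V)$-submodule generated by $t$. For $u\in V$ we have
\[
\tau_ut-t=u\wedge t(u),\qquad\text{where}\quad t(u)=\sum_j\bigl(\langle x_j,u\rangle y_j-\langle y_j,u\rangle x_j\bigr),
\]
and $\langle t(u),u\rangle=0$. If $u$ and $t(u)$ were dependent modulo $2$ for every $u$, then $u\mapsto t(u)$ would be a scalar modulo $2$, and $t$ would reduce to a multiple of $\omega$. So this submodule contains $u\wedge u'$ for some orthogonal vectors $u,u'$ that are independent modulo $2$.

The group $\Sp(V)$ is transitive on such pairs $(u,u')$. Every $x\wedge y$ with $\langle x,y\rangle=0$ is a multiple of the bivector of such a pair. Hence $\ell_a(x\wedge y)=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lAppendix}]
By the assumption on $q$, the quadratic space $H/2H$ contains three mutually orthogonal anisotropic planes. Lifting them, we find part of a symplectic basis $e_1,f_1,e_2,f_2,e_3,f_3$ of $H$ with $\langle e_i,f_i\rangle=1$ and $q(e_i)=q(f_i)=1$. Consider the tensors
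\begin{align*}
s_0&=[f_1-f_2,\ f_2-f_3,\ e_1+e_2+e_3],&
s_1&=[f_2-f_1,\ f_3,\ e_1+e_2],\\
s_2&=[f_1,\ f_2-f_3,\ e_2+e_3],&
s_3&=[f_2,\ f_3-f_1,\ e_1+e_3].
\end{align*}
Each has pairwise orthogonal entries. Proposition \ref{pIsotropic} gives $\ell(s_0)=0$, since $q(e_1+e_2+e_3)=1$. In the other three, write the last entry as
\[
e_i+e_j=(e_i+e_j+f_k)-f_k,\qquad\{i,j,k\}=\{1,2,3\}.
\]
Both terms have $q=1$ and are orthogonal to the first two entries. So $\ell$ vanishes on $s_1,s_2,s_3$ as well.

By the same proposition, $\ell$ vanishes on every $[f_i,f_j,e_k]$ with $k\notin\{i,j\}$. Modulo these tensors we have
\begin{align*}
s_0&\equiv[f_1,f_2,e_1+e_2]-[f_1,f_3,e_1+e_3]-[f_2,f_2,e_2]+[f_2,f_3,e_2+e_3],\\
s_1&\equiv[f_2,f_3,e_2]-[f_1,f_3,e_1],\\
s_2&\equiv[f_1,f_2,e_2]-[f_1,f_3,e_3],\\
s_3&\equiv[f_2,f_3,e_3]-[f_2,f_1,e_1].
\end{align*}
Therefore $s_0-s_1-s_2-s_3$ is congruent to
\[
s=[f_1,f_2,e_1]+[f_2,f_1,e_1]-[f_2,f_2,e_2].
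\]
It follows that $s\in S$ and $\ell(s)=0$. On the other hand,
\[
s=[f_1+f_2,f_1+f_2,e_1]-[f_1,f_1,e_1]-[f_2,f_2,e_1+e_2],
\]
so (i) gives $\ell(s)=\frac m2(-1+1+1)=\frac m2$. Hence $m$ is even.
\end{proof}

\end{document}
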